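\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{ass}[lemma]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\Theta}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\del}{\partial}

\begin{document}

\title[Pinching and loss of roundness]{Pinching and loss of roundness for contracting curvature flows of degree less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed, strictly convex hypersurfaces of $\R^{n+1}$, $n\geq2$, contracting by a power $0<p<1$ of a $1$-homogeneous curvature function, such as the mean curvature or $\sigma_l^{1/l}$ with $l<n$. We show that the round point theorem fails for every such $p$. Sufficiently long hypersurfaces with round cross sections shrink to a point, but their blow-up is a cylinder, and we find the exact rate at which circumradius over inradius diverges. Whenever the sphere is linearly stable, this happens for an open set of initial data, and there is also a closed, strictly convex, self-similar solution which is not a sphere.
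\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the contracting flows
\begin{equation}\label{flow}
\dot X=-F^p\nu,\qquad 0<p<1,
\end{equation}
of closed, strictly convex hypersurfaces $M_t\subset\R^{n+1}$, $n\geq2$. Here $\nu$ is the outward unit normal and $F$ is a curvature function of degree one. The main examples are the mean curvature $H$ and the roots $\sigma_l^{1/l}$, $l<n$, of the elementary symmetric polynomials.

For $F=H$, Schulze \cite{Sch05} proved that $M_t$ shrinks to a point for every $p>0$. If $p=1$, this point is round by Huisken's theorem \cite{Hui}, i.e.\ the rescaled hypersurfaces converge to a sphere. We address the question whether roundness survives for $p<1$.

There are good reasons to expect that it does for $p$ close to $1$. For every $F$ the shrinking sphere is linearly stable, up to translations in space and time, as soon as $p>\frac n{n+2}$. For curves and for $F=\sigma_n^{1/n}$ all convex solutions do become round in this range, cf.\ \cite{And03,AGN,BCD}. We prove that these two cases are exceptional: for the other $\sigma_l$ the answer is negative for every $p<1$.

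Our pinching estimate is in the spirit of Scheuer's proof of asymptotical roundness for expanding flows \cite{Scheuer}. There a weak decay estimate is improved to a pinching estimate which is not scale invariant and whose exponent is dictated by $p$. It confines the hypersurfaces to thin shells around spheres with moving centers, and the centers converge. For cylinders the relevant pinching is
\begin{equation}\label{idea}
c^{-1}F^p\leq\kappa_1\leq cF^p,
\end{equation}
which for $p<1$ drives $\kappa_1/F$ to zero as the curvature blows up. The moving centers have an analogue in our moving axes.

We work with the following class of curvature functions.

\begin{ass}\label{F}
Let $\G\subset\R^n$ be an open, convex, symmetric cone which contains the positive cone $\G_+$. Let $F\in C^\infty(\G)\cap C^0(\bar\G)$ be symmetric and $1$-homogeneous, with $F>0$ and $\del F/\del\kappa_i>0$ in $\G$ and $F=0$ on $\del\G$. Let $n=m+k$ with $m,k\geq1$ and suppose:
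\begin{enumerate}[(i)]
\item The curvature vector $(0,\dots,0,1,\dots,1)$ of $\R^m\times\Sp^k$ lies in $\G$. We normalize $F$ to be $1$ at this point.
\item The function $F_*(r_1,\dots,r_n)=F(r_1^{-1},\dots,r_n^{-1})^{-1}$ is concave in $\G_+$, and $F(1,\dots,1,\lambda)\to\infty$ as $\lambda\to\infty$.
\end{enumerate}
\end{ass}

Up to a constant factor, $\sigma_l^{1/l}$ on its G{\aa}rding cone satisfies this assumption whenever $l\leq k\leq n-1$. We write $\hat M$ for the convex body bounded by $M$, and $(y,x)\in\R^m\times\R^{k+1}$ for the points of $\R^{n+1}$. Our main result reads as follows.

\begin{thm}\label{Main}
Let $n\geq2$, $0<p<1$ and let Assumption \ref{F} hold. Then there is $\Lambda=\Lambda(n,k,p,F)>1$ with the following property. Let $M_0$ be a smooth, closed, strictly convex hypersurface with
\begin{equation}\label{long}
B^m_\Lambda\times B^{k+1}_{1-1/\Lambda}\subset\hat M_0\subset\R^m\times B^{k+1}_1.
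\end{equation}
In case $p\leq\frac k{k+2}$ suppose in addition that $M_0$ is invariant under the action of $O(k+1)$ on the second factor. Then:
\begin{enumerate}[(i)]
\item The solution of \eqref{flow} is smooth and strictly convex on a finite interval $[0,T^*)$ and shrinks to a point $Q$ as $t\to T^*$.
\item Let $\T(t)=((1+p)(T^*-t))^{\frac1{1+p}}$. In suitable Euclidean coordinates with origin $Q$,
\[
\T^{-1}M_t\to\R^m\times\Sp^k\quad\text{in }C^\infty_{\mathrm{loc}}.
\]
\item For every $K>0$ there is $c>0$, such that for $t$ close to $T^*$
\[
c^{-1}F^p\leq\kappa_1\leq\dots\leq\kappa_m\leq cF^p\quad\text{on }M_t\cap\{|y|\leq K\T\}.
\]
\item There is $c>0$, such that for $t$ close to $T^*$
\[
B^m_{c^{-1}\sqrt{T^*-t}}\times B^{k+1}_{\T/2}\subset\hat M_t\subset B^m_{c\sqrt{T^*-t}}\times B^{k+1}_{2\T}.
\]
In particular the ratio of circumradius and inradius is comparable to $(T^*-t)^{-\frac{1-p}{2(1+p)}}$.
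\end{enumerate}
\end{thm}

Part (i) does not use \eqref{long} and we claim no novelty for it, compare \cite{Sch05,AMZ}. Since $\frac k{k+2}<\frac n{n+2}$, no symmetry is required in the range where the sphere is linearly stable. In that range we find a further obstruction to roundness.

\begin{thm}\label{Shrinker}
Let $n\geq2$, $\frac n{n+2}<p<1$ and let Assumption \ref{F} hold, where item (ii) may be omitted. Then there is a smooth, closed, strictly convex hypersurface of revolution, different from a sphere, which satisfies
\begin{equation}\label{soliton}
F^p=\langle X,\nu\rangle.
\end{equation}
\end{thm}

Choosing $k=l$ and $p=l\alpha$, we obtain the following for the classical speeds.

\begin{cor}\label{sigma}
Let $1\leq l\leq n-1$. For every $0<\alpha<\frac1l$ there are smooth, closed, strictly convex hypersurfaces which do not become round under the flow with speed $\sigma_l^\alpha$. If $\frac1{l+2}<\alpha<\frac1l$, they include a non-empty set which is open with respect to the Hausdorff distance. If $\frac n{l(n+2)}<\alpha<\frac1l$, the equation $\sigma_l^\alpha=\langle X,\nu\rangle$ has a closed, strictly convex solution which is not a sphere.
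\end{cor}

Let us compare this with what is known. For $p=1$, Huisken's theorem was extended to $\sigma_n^{1/n}$ and $\sigma_2^{1/2}$ by Chow \cite{Chow85,Chow87}, in the second case under a pinching condition, and to large classes of speeds including all $\sigma_l^{1/l}$ by Andrews \cite{And94,And07}. For $p>1$, sufficiently pinched hypersurfaces become round by work of Schulze \cite{Sch06} and Andrews and McCoy \cite{AM}. Recently Luo, Wei, Zhang and Zhou \cite{LWZZ} treated the speeds $\sigma_l$ without any pinching. Gao, Li and Ma \cite{GLM} proved that spheres are the only closed, strictly convex solutions of $\sigma_l^\alpha=\langle X,\nu\rangle$ if $\alpha\geq\frac1l$. By Corollary \ref{sigma}, for $l<n$ the exponent $\frac1l$ cannot be lowered, either in their theorem or in the convergence theorems.

For $p<1$ the limiting shape has mainly been studied for curves \cite{And02,And03} and for the Gauss curvature \cite{AGN,BCD}. There roundness fails only when the sphere ceases to be linearly stable. Andrews, McCoy and Zheng \cite{AMZ} found speeds for which convexity or smoothness is lost, and speeds for which hypersurfaces with cylindrical parts collapse to discs. None of this occurs in the situation of Theorem \ref{Main}. We know of no earlier work which decides the question of roundness for $H^p$ or $\sigma_l^{p/l}$, $l<n$, for any $p\in(\frac n{n+2},1)$.

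We use two well established techniques. One is improvement of flatness by compactness, together with the small perturbation theorem of Savin \cite{Savin} in its parabolic form due to Wang \cite{Wang}. The other is the spectral analysis of necks in Gaussian spaces, as in \cite{AV}.

\section{Notation and definitions}
The closed ball of radius $r$ around the origin of $\R^d$ is $B^d_r$. Strictly convex means that the principal curvatures $\kappa_1\leq\dots\leq\kappa_n$ are positive. The principal radii are $r_i=\kappa_i^{-1}$ and the support function is $h=\langle X,\nu\rangle$. \emph{Coordinates} are always Euclidean coordinates $X=(y,x)\in\R^m\times\R^{k+1}$. Their \emph{axis} is $\{x=0\}$, and the \emph{slice} of $\hat M$ over $y$ is $\{x:(y,x)\in\hat M\}$.

\subsection*{Curvature functions}
We regard $F$ and $F_*$ also as functions of symmetric matrices. Since $\G+\bar\G_+\subset\G$, the extension of $F$ by zero is continuous and non-decreasing on all symmetric matrices. Hence \eqref{flow} obeys the avoidance principle. At a diagonal matrix the second derivative of $F_*$ in a direction $B$ is
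\begin{equation}\label{second}
D^2F_*(B,B)=\sum_{i,j}\del_i\del_jF_*\,B_{ii}B_{jj}+\sum_{i\neq j}\frac{\del_iF_*-\del_jF_*}{r_i-r_j}B_{ij}^2,
\end{equation}
with the usual interpretation if $r_i=r_j$, cf.\ \cite{And07}. By concavity, the first sum and each term of the second one are non-positive, and $\sum_i\del_iF_*\geq F_*(1,\dots,1)$.

\subsection*{Evolution equations}
In the Gauss map parametrization the $r_i$ are the eigenvalues of the Codazzi tensor $r_{ij}=\nabla_i\nabla_jh+h\delta_{ij}$ on $\Sp^n$, and the flow is $\dot h=-\Psi$ with $\Psi=F^p=F_*^{-p}$. Put
\[
a^{ij}=-\frac{\del\Psi}{\del r_{ij}},\qquad a=\sum_ia^{ii},\qquad L=a^{ij}\nabla_i\nabla_j.
\]
Then $a^{ij}r_{ij}=p\Psi$ and
\begin{equation}\label{EvPsi}
(\del_t-L)\Psi=a\Psi,\qquad(\del_t-L)h=ah-(1+p)\Psi.
\end{equation}
Where $(r_{ij})$ is diagonal, the identity $\nabla_1\nabla_1r_{ii}=\nabla_i\nabla_ir_{11}+r_{ii}-r_{11}$ gives
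\begin{equation}\label{Evr}
(\del_t-L)r_{11}=(p-1)\Psi-ar_{11}-\frac{1+p}p\frac{\Psi_1^2}\Psi+pF_*^{-p-1}D^2F_*(\nabla_1r,\nabla_1r).
\end{equation}

Over the set of those $y$ for which $(y,0)$ is an interior point of $\hat M_t$, the hypersurface is a smooth graph
\[
\{(y,u(y,\omega,t)\omega):\omega\in\Sp^k\},
\]
and $u$ is concave in $y$. It satisfies
\begin{equation}\label{graph}
\dot u=-vF^p,\qquad v^2=1+|D_yu|^2+u^{-2}|\nabla_\omega u|^2.
\end{equation}
On the tangent vectors $\del X/\del y^i$ the second fundamental form equals $-v^{-1}D_y^2u$.

The shrinking cylinders $u=R(t)$, $\dot R=-R^{-p}$, solve \eqref{graph}. A variation $g$ of $u=R$ changes the two diagonal blocks of the Weingarten map by $-D_y^2g$ and $-R^{-2}(\nabla_\omega^2g+g\,\mathrm{id})$. Therefore, in terms of $\phi=R^pg$, the linearization of \eqref{graph} is
\begin{equation}\label{lin}
\dot\phi=\beta R^{1-p}\Delta_y\phi+\frac pkR^{-1-p}\Delta_\omega\phi,\qquad\beta=p\frac{\del F}{\del\kappa_1}(0,\dots,0,1,\dots,1)>0.
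\end{equation}
The first three eigenvalues of $-\Delta_\omega$ are $0$, $k$ and $2(k+1)$.

\begin{rem}
Constants called $C$ depend only on $n$, $k$, $p$ and $F$. Positive constants called $c$ may also depend on $M_0$. Both may change from line to line. We freely use the invariance of \eqref{flow} under $(X,t)\mapsto(\lambda X,\lambda^{1+p}t)$.
\end{rem}

\begin{lemma}\label{Reg}
There is $\e_0>0$ with the following property. Let $R$ be a shrinking cylinder and $R(t_0)=1$. Let $u$ solve \eqref{graph} with $|u-R|\leq\e\leq\e_0$ for $|y-y_0|\leq1$ and all $t$ with $1\leq R(t)\leq\frac32$. Then each derivative of $u-R$ of order $j$ is bounded by $C_j\e$ at the points $(y_0,\omega,t_0)$.
\end{lemma}

\begin{proof}
The small perturbation theorem \cite{Wang} concerns equations $\dot g=G(D^2g,Dg,g,\xi,t)$. Suppose that $G$ is non-decreasing in $D^2g$, that $g=0$ is a solution, and that $G$ is smooth and uniformly elliptic for small $(D^2g,Dg,g)$. Then a solution with sufficiently small supremum has an arbitrarily small interior $C^{2,\alpha}$-norm. In local charts of the cylinder this applies to $g=u-R$. Schauder theory then bounds all derivatives of $g$. So $g$ solves a linear, homogeneous, uniformly parabolic equation with controlled smooth coefficients, and the interior estimates for that equation give the claim.
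\end{proof}

\section{First pinching estimate and barriers}
The lower bound in \eqref{idea} holds for all strictly convex solutions.

\begin{prop}\label{Lower}
Let $0<p<1$, let Assumption \ref{F} hold and let $M_0$ be smooth, closed and strictly convex. Then $\min_{M_t}\kappa_1F^{-p}$ is non-decreasing, and Theorem \ref{Main}(i) holds.
\end{prop}

\begin{proof}
Suppose that $\Psi r_1$ attains its maximum $N$ over $\Sp^n\times[t_0,t_1]$ at a time larger than $t_0$. At this point let $(r_{ij})$ be diagonal and let $r_1$ have multiplicity $j$. The smooth function $\varphi=N/\Psi$ touches $r_1$ from above. Hence $\dot\varphi\leq\dot r_{11}$, and by the perturbation formulae for an extreme eigenvalue, cf.\ \cite[Lemma~5]{BCD},
\[
\nabla_ir_{1l}=\varphi_i\delta_{1l}\quad(l\leq j),\qquad\nabla_i\nabla_i\varphi\geq\nabla_i\nabla_ir_{11}+2\sum_{l>j}\frac{(\nabla_ir_{1l})^2}{r_1-r_l}.
\]
The Codazzi equations give $\nabla_1r_{1l}=\varphi_l$ for all $l$, so $\varphi_l=0$ for $1<l\leq j$. We keep the last sum only for $i=1$, and in \eqref{second} only the pairs $\{1,l\}$ with $l>j$. Then \eqref{Evr} yields
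\[
(\del_t-L)\varphi\leq(p-1)\Psi-ar_1-\frac{1+p}p\frac{\Psi\varphi_1^2}{r_1^2}-2\sum_{l>j}\frac{a^{ll}\varphi_l^2}{r_1-r_l}.
\]
By \eqref{EvPsi} the left hand side equals $-ar_1-2r_1^{-1}\sum_ia^{ii}\varphi_i^2$. Since $2a^{11}r_1\leq2p\Psi\leq\frac{1+p}p\Psi$, we arrive at $0\leq(p-1)\Psi$, a contradiction.

The rest is standard. Enclosing spheres show $T^*<\infty$. As $\min\Psi$ is non-decreasing, we have $r_1\leq c$. Suppose that the inradius does not tend to zero, so that $h\geq2\e>0$ for a suitable origin. Following Tso \cite{Tso}, at a spatial maximum of $Z=\Psi/(h-\e)$ we find
\[
\dot Z\leq\frac Z{h-\e}\big((1+p)\Psi-\e a\big),\qquad a\geq C^{-1}\Psi^{1+\frac1p}.
\]
So $F$ is bounded, and by Assumption \ref{F}(ii) the curvatures stay in a compact subset of $\G_+$. The equation $\dot h=-F_*^{-p}$ is concave, so the estimates of Krylov and Schauder extend the flow beyond $T^*$, which is impossible. Thus the inradius tends to zero. By Blaschke's rolling theorem $\hat M_t$ is an intersection of balls of radius $c$, and hence the diameter tends to zero as well.
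\end{proof}

From now on $\T$ is the function in Theorem \ref{Main}, i.e.\ the shrinking cylinder which vanishes at $T^*$, and we put $\hat M_{T^*}=\{Q\}$. The next two lemmata compare the slices of $\hat M_t$ with shrinking cylinders. They hold in arbitrary coordinates.

\begin{lemma}\label{Slice}
Let $\bar u(y,t)=\max\{|x|:(y,x)\in\hat M_t\}$. For fixed $y$ the function $\bar u^{1+p}-\T^{1+p}$ is non-increasing as long as the slice is non-empty. In particular $\bar u(y,t)\geq\T(t)$, if the slice over $y$ contains $Q$.
\end{lemma}

\begin{proof}
If the slice is non-empty at time $t_1$, it meets the interior of $\hat M_t$ for $t<t_1$. At a point which realizes $\bar u$, the $x$-component of $\nu$ is then $bx/|x|$ with $0<b\leq1$. On the $k$-dimensional tangent space of the boundary of the slice, the second fundamental form of $M_t$ is at least $b/\bar u$. So $k$ principal curvatures are at least $b/\bar u$ and the others are positive, whence $F\geq b/\bar u$. The boundary of the slice moves inwards with speed
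\[
b^{-1}F^p\geq b^{p-1}\bar u^{-p}\geq\bar u^{-p}.
\]
Thus the locally Lipschitz function $\bar u(y,\cdot)$ satisfies $\del_t\bar u\leq-\bar u^{-p}$ almost everywhere.
\end{proof}

\begin{lemma}\label{Ell}
For $0<\delta\leq1$ let $E_\delta(r)=\{|x|^2+\delta|y-y_0|^2\leq r^2\}$. If $E_\delta(r_0)\subset\hat M_{t_0}$, then $E_\delta(r(t))\subset\hat M_t$ as long as
\[
r(t)^{1+p}=r_0^{1+p}-(1+C\delta)(1+p)(t-t_0)
\]
is positive. In particular $r_0\leq(1+C\delta)\T(t_0)$.
\end{lemma}

\begin{proof}
Let $y_0=0$. The support function of $E_\delta(1)$ satisfies $1\leq h\leq\delta^{-1/2}$. The principal curvatures are $\delta h$, $\delta h^3$ and $h$, with multiplicities $m-1$, $1$ and $k$. With $z=\delta h^2\leq1$ we get $F\leq hF(z,\dots,z,1,\dots,1)\leq h(1+C_1z)$, and so
\[
F^p\leq h^p(1+C_1z)\leq(1+C\delta)h.
\]
Indeed, the second inequality is clear if $h^{1-p}\geq1+C_1$, and otherwise $z\leq C\delta$. Hence $\del E_\delta(r(t))$ moves inwards at least with speed $F^p$, and the avoidance principle applies. The last claim follows because $r$ has to vanish not later than $T^*$.
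\end{proof}

We will combine this lemma with the elementary inclusion
\begin{equation}\label{parab}
E_{4\delta}(r_0)\subset\{|x|\leq r_0-\delta|y-y_0|^2\},\qquad0<r_0\leq2.
\end{equation}

\section{Oscillation decay}\label{Osc}
In this section we prove Theorem \ref{Main}(ii). If $p\leq\frac k{k+2}$, which we call the \emph{symmetric case}, all flows are $O(k+1)$-invariant and all coordinates have the axis of symmetry as their axis.

\begin{defn}
$M_t$ is \emph{$\delta$-cylindrical} in the coordinates $(y,x)$, if $Q$ lies in the slice over $y=0$ and
\[
\{|x|\leq1-\delta(1+|y|^2)\}\subset\T(t)^{-1}\hat M_t\subset\{|x|\leq1+\delta(1+|y|^2)\}.
\]
Coordinates $X$ and $X'$ are \emph{$\delta$-close at scale $r$}, if $|X'-X|\leq\delta(r+|X|)$ everywhere.
\end{defn}

\begin{rem}\label{Change}
Let $\delta$ be small and let $M_t$ be $\delta$-cylindrical. By convexity $|x|\leq2(1+|y|)$ on $\T^{-1}\hat M_t$. A change to coordinates which are $C\delta$-close at scale $\T(t)$ therefore moves the points of this set by at most $C'\delta(1+|y|)$. Hence $M_t$ is $C''\delta$-cylindrical in the new coordinates, provided that $Q$ still lies over $y=0$.
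\end{rem}

Condition \eqref{long} does not tell us where $Q$ is. We first show that it is far from the ends of $M_0$.

\begin{lemma}\label{Start}
For every $\delta>0$ there is $\Lambda$, such that \eqref{long} implies that $M_0$ is $\delta$-cylindrical after a translation in $y$.
\end{lemma}

\begin{proof}
Take a sequence of initial hypersurfaces with $\Lambda\to\infty$, translated such that $Q$ lies over $y=0$. By Lemmata \ref{Slice} and \ref{Ell} we have $\T(0)\to1$. It suffices to show that the bodies $\hat M_0$ converge locally to $Z=\R^m\times B^{k+1}_1$. Otherwise a subsequence converges to a proper closed convex subset of $Z$. As $Z$ is the convex hull of $\del Z$, these bodies eventually avoid a fixed open set $U$ which meets $\del Z$.

Let $R$ be the shrinking cylinder with $R(0)=1$ and let $R(t_1)=\frac12$. Let $\chi$ be the bounded solution of \eqref{lin} with smooth, non-negative, non-zero initial values which are compactly supported in $U\cap\del Z$. Then $\chi(\cdot,t_1)>0$. For small $\eta>0$ the graph of
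\[
u_\eta=R+R^{-p}\big(\eta^{3/2}(1+t)-\eta\chi\big)
\]
satisfies $\dot u_\eta+vF^p=R^{-p}\eta^{3/2}+O(\eta^2)>0$ on $[0,t_1]$. It strictly encloses $\hat M_0$, and hence it encloses $\hat M_{t_1}$. Fix $\eta$ so small that also $\max_\omega u_\eta(0,\omega,t_1)<\frac12$. This contradicts $\bar u(0,t_1)\geq\T(t_1)\to\frac12$.
\end{proof}

\begin{lemma}\label{Prop}
Let $\T(t_0)=1$ and let $M_{t_0}$ be $\delta$-cylindrical, $\delta\leq\frac18$. Then for $t_0\leq t<T^*$
\begin{equation}\label{P}
\{|x|\leq\T-C\T^{-p}\delta(1+|y|^2)\}\subset\hat M_t\subset\{|x|\leq\T+C\T^{-p}\delta(1+|y|^2)\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $y_0$ and put $s=\delta(1+|y_0|^2)$. Lemma \ref{Slice} gives
\[
\bar u(y_0,t)\leq\big((1+s)^{1+p}-1+\T^{1+p}\big)^{\frac1{1+p}}\leq\T+\T^{-p}s,
\]
since the middle term is concave in $s$. For the first inclusion we may assume $s\leq\frac14$. The body $\hat M_{t_0}$ contains $\{|x|\leq1-2s-2\delta|y-y_0|^2\}$. By \eqref{parab} and Lemma \ref{Ell}, the slice of $\hat M_t$ over $y_0$ contains $B^{k+1}_r$ with $r^{1+p}=\T^{1+p}-Cs$, if this number is positive. In that case $r\geq\T-C\T^{-p}s$.
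\end{proof}

Estimate \eqref{P} deteriorates as $\T$ decreases. The central step is that after an adjustment of the axis we gain instead.

\begin{prop}\label{Improve}
There are $\theta\in(0,\frac14)$, $\delta_0>0$ and $C$ with the following property. Let $M_{t_0}$ be $\delta$-cylindrical with $0<\delta\leq\delta_0$ and let $\T(t_1)=\theta\,\T(t_0)$. Then $M_{t_1}$ is $\frac\delta2$-cylindrical in coordinates which are $C\delta$-close to the given ones at scale $\T(t_0)$.
\end{prop}

\begin{proof}
Normalize $t_0=0$ and $\T(0)=1$. The constants $C$ below do not depend on $\theta$, which is fixed at the end. It suffices to consider a sequence of flows with $\delta=\delta_j\to0$ and to prove the conclusion for large $j$ along a subsequence.

\emph{Step 1: The linear problem.} By \eqref{P} and Lemma \ref{Reg}, a subsequence of
\[
\phi_j=\delta_j^{-1}\T^p(u_j-\T)
\]
converges locally smoothly on $\R^m\times\Sp^k\times\{0<\T<\frac23\}$. The limit $\phi$ solves \eqref{lin} with $R=\T$, and $|\phi|\leq C(1+|y|^2)$. Solutions of polynomial growth are determined by their initial values, so
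\[
\phi|_{\T=\theta}=\exp\Big(\frac\beta2\big(\tfrac14-\theta^2\big)\Delta_y\Big)\exp\Big(\frac pk\log\frac1{2\theta}\,\Delta_\omega\Big)\phi|_{\T=1/2}.
\]
The first factor bounds the $y$-derivatives on $\{|y|\leq1\}$ independently of $\theta$. The second one fixes the mean value over $\Sp^k$, multiplies the first spherical harmonics by $(2\theta)^p$, and reduces the remainder by a factor $C\theta^{2p(k+1)/k}$ in the supremum norm. Put
\[
\mu=\min\Big(1-p,\ \frac{k+2}kp-1\Big)>0,
\]
and $\mu=1-p$ in the symmetric case, where only the mean value is present. Taylor expansion in $y$ provides affine maps $A\colon\R^m\to\R$ and $B\colon\R^m\to\R^{k+1}$ with coefficients bounded by $C$, such that at time $t_1$
\begin{equation}\label{Taylor}
|\phi-A(y)-\theta^p\langle B(y),\omega\rangle|\leq C(|y|^2+\theta^{1+p+\mu})\qquad\text{for }|y|\leq1.
\end{equation}
In the symmetric case $B=0$.

\emph{Step 2: Moving the axis.} We pass to coordinates with axis $\{x=\delta_jB(y)\}$, in which $Q$ lies over $y=0$. Since $|Q|\leq2$, they can be chosen $C\delta_j$-close to the old ones at scale $1$. By Remark \ref{Change}, \eqref{P} remains true with a larger constant. The new graph functions are $u_j-\delta_j\langle B(y),\omega\rangle+o(\delta_j)$, locally uniformly. Hence in the new coordinates \eqref{Taylor} holds with $B=0$, and for large $j$ it holds with $\phi_j$ in place of $\phi$.

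For $|y|\geq1$ we use \eqref{P} and $1+|A(y)|\leq C|y|^2$ instead. After a dilation by $\theta^{-1}$ the two ranges combine to
\begin{equation}\label{tilted}
\{|x|\leq1+\ell(y)-\e(1+|y|^2)\}\subset\theta^{-1}\hat M_{t_1}\subset\{|x|\leq1+\ell(y)+\e(1+|y|^2)\},
\end{equation}
where $\ell(y)=\delta_j\theta^{-1-p}A(\theta y)$ and $\e=C\theta^\mu\delta_j$.

\emph{Step 3: The affine part is small.} For the dilated flow we have $\T=1$ at the time under consideration. Since $Q$ lies over $y=0$, Lemma \ref{Slice} gives $\ell(0)\geq-\e$. Completing the square, the left hand set in \eqref{tilted} is $\{|x|\leq r_0-\e|y-y_0|^2\}$ for some $y_0$, where
\[
r_0=1+\ell(0)-\e+\frac{|D\ell|^2}{4\e}.
\]
We have $r_0\to1$ as $j\to\infty$. So \eqref{parab} and Lemma \ref{Ell} apply and give $r_0\leq1+C\e$. The two inequalities together imply $|\ell(0)|+|D\ell|\leq C\e$. By \eqref{tilted}, $M_{t_1}$ is $C\theta^\mu\delta_j$-cylindrical. It remains to choose $\theta$ with $C\theta^\mu\leq\frac12$.
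\end{proof}

The corrections of the axes are summable, so we can pass to a single system of coordinates.

\begin{cor}\label{Axis}
For sufficiently large $\Lambda$, under the hypotheses of Theorem \ref{Main}, there are $\gamma>0$ and coordinates with origin $Q$, in which $M_t$ is $c\T^\gamma$-cylindrical for all $t$ close to $T^*$. In particular Theorem \ref{Main}(ii) holds.
\end{cor}

\begin{proof}
Choose $\Lambda$ from Lemma \ref{Start} for $\delta=\delta_0$ and let $\T(t_j)=\theta^j\T(0)$. By induction $M_{t_j}$ is $2^{-j}\delta_0$-cylindrical in coordinates $X_j$, where $X_j$ and $X_{j+1}$ are $C2^{-j}\delta_0$-close at scale $\T(t_j)$. So the $X_j$ converge, and the limit is $C2^{-j}\delta_0$-close to $X_j$ at scale $\T(t_j)$. Its origin is $Q$, because $|X_j(Q)|\leq2\T(t_j)$. Now apply Remark \ref{Change} at the times $t_j$ and Lemma \ref{Prop} in between, and define $\gamma$ by $\theta^\gamma=\frac12$. Smooth convergence follows from Lemma \ref{Reg}.
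\end{proof}

\section{Improved pinching estimates}
We keep the coordinates of Corollary \ref{Axis} and only consider times close to $T^*$. So far we know $\kappa_m\leq cF^{1-\gamma}$ at distances of order $\T$ from $Q$, for some small $\gamma$. We now improve this to the exponent which matches Proposition \ref{Lower}.

\begin{prop}\label{Upper}
For every $K>0$ there is $c_K$, such that for $t$ close to $T^*$
\begin{equation}\label{core}
|D_yu|+\T|D_y^2u|\leq c_K\T^{1-p}\qquad\text{for }|y|\leq K\T.
\end{equation}
Consequently Theorem \ref{Main}(iii) holds.
\end{prop}

\begin{proof}
Let $\tau=-\log\T$ and $\tilde u(y,\omega,\tau)=\T^{-1}u(\T y,\omega,t)$. By Corollary \ref{Axis} and Lemma \ref{Reg}, $\tilde u-1$ and all its spatial derivatives are $O(e^{-\gamma\tau/2})$ on $\{|y|\leq e^{\gamma\tau/4}\}$. We differentiate
\[
\del_\tau\tilde u=\tilde u-\langle y,D_y\tilde u\rangle-vF^p
\]
with respect to $y^i$. Then $g=\del\tilde u/\del y^i$ solves a linear homogeneous equation, whose coefficients differ on this set by $O(e^{-\gamma\tau/2})$ from those of $\del_\tau g=\mathcal Lg$, where
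\[
\mathcal L=\beta\Delta_y-\langle y,D_y\rangle+\frac pk\Delta_\omega+p.
\]

The operator $\mathcal L$ is self-adjoint in $L^2(e^{-|y|^2/2\beta}dy\,d\omega)$, whose norm we denote by $\|\cdot\|$. Its eigenvalues are
\[
p-j-\frac pkl(l+k-1),\qquad j,l=0,1,2,\dots
\]
Those with $l\geq2$ are less than $-1$ if $p>\frac k{k+2}$, and in the symmetric case only $l=0$ occurs. Hence, apart from $p$ and $0$, all relevant eigenvalues are at most $p-1$.

Let $\hat g=\zeta(e^{-\gamma\tau/4}y)g$, where $\zeta$ is smooth, supported in the open unit ball and equal to $1$ on $B^m_{1/2}$. Then $\del_\tau\hat g=\mathcal L\hat g+E$, where
\[
|E|\leq ce^{-\gamma\tau/2}\big(|\hat g|+|\nabla\hat g|+|\nabla^2\hat g|\big)+c\,\mathbf 1_{\{2|y|\geq e^{\gamma\tau/4}\}}.
\]
The norm of the last term decays faster than any exponential. All spatial derivatives of $\hat g$ are bounded, so $\|\mathcal L^N\hat g\|\leq c_N$ for each $N$. Bochner's formula and the spectral theorem give
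\[
\|\nabla\hat g\|+\|\nabla^2\hat g\|\leq C\big(\|\hat g\|+\|\mathcal L\hat g\|\big)\leq c_N\|\hat g\|^{1-1/N}.
\]

Suppose that $\|\hat g\|\leq ce^{-\lambda\tau}$ for some $\lambda>0$, as is the case for $\lambda=\frac\gamma2$. Choose $\lambda'\in(\lambda+\frac\gamma4,\lambda+\frac\gamma2)$ with $\lambda'\neq1-p$. Taking $N$ large we obtain $\|E\|\leq ce^{-\lambda'\tau}$. The components of $\hat g$ for the eigenvalues $p$ and $0$ tend to zero, so integration from $\tau=\infty$ shows that they are $O(e^{-\lambda'\tau})$. For the remaining part we use Duhamel's formula from a fixed initial time. This yields
\[
\|\hat g\|\leq ce^{-\min(\lambda',1-p)\tau}.
\]
After finitely many repetitions we reach $\|\hat g\|\leq ce^{-(1-p)\tau}$. Interior estimates for the linear equation of $g$ now give \eqref{core}.

By \eqref{core} and the min-max principle, $\kappa_m\leq c\T^{-p}$ for $|y|\leq K\T$. In this region $\T F\to1$. The lower bound in (iii) is Proposition \ref{Lower}.
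\end{proof}

To determine the length of $M_t$ we have to carry the gradient estimate in \eqref{core} from the scale $\T$ to the much larger scale $\sqrt{T^*-t}$. An inequality $|u/\T-1|\leq\e$ at $y$ will include the statement that the slice over $y$ lies between $B^{k+1}_{(1-\e)\T}$ and $B^{k+1}_{(1+\e)\T}$.

\begin{prop}\label{Length}
For every sufficiently small $\e>0$ there is $\eta>0$, such that for $t$ close to $T^*$
\begin{equation}\label{wide}
|u/\T-1|\leq\e\qquad\text{for }|y|\leq\varrho(t):=\eta\sqrt{T^*-t}.
\end{equation}
\end{prop}

\begin{proof}
We choose a large number $N$, then $K\geq\max(4,\e^{-1})$ large compared to $N$, and finally $\eta$ small. Let $w$ be any of the functions $\dot u^{-1}\del u/\del y^i$. By Corollary \ref{Axis} and Proposition \ref{Upper} there are $t_1$ and $A$, independent of $\eta$, with
\begin{equation}\label{inner}
|u/\T-1|\leq\frac\e4,\qquad|w|\leq\frac{AK}2\T\qquad\text{for }|y|\leq K\T,\ t\geq t_1.
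\end{equation}
The ratio $\varrho/\T$ increases to infinity. Define $t_2$ by $4\varrho(t_2)=K\T(t_2)$. Then $t_2\to T^*$ as $\eta\to0$, and \eqref{wide} holds on $[t_1,t_2]$. Suppose that it holds on $[t_1,t_3]$ for some $t_3\geq t_2$. By continuity it suffices to show that it then holds at $t_3$ with $\frac\e2$ in place of $\e$.

Let $t\leq t_3$ and suppose that the time $t'$ given by $T^*-t'=100(T^*-t)$ satisfies $t'\geq t_1$. At time $t'$ we have $|u/\T-1|\leq\e$ for $|y|\leq\max(10\varrho(t),\T(t')/\e)$. Lemma \ref{Slice}, and Lemma \ref{Ell} with $\delta=4\e^2$, imply that at time $t$
\[
|u/\T-1|\leq C\e\qquad\text{for }|y|\leq5\varrho(t).
\]
For small $\e$ and $\eta$, Lemma \ref{Reg} therefore applies at all points with $|y|\leq4\varrho$ and $t_2\leq t\leq t_3$. There $-\dot u$ is comparable to $\T^{-p}$. Concavity in $y$ gives $|D_yu|\leq C\e\T/\varrho$, and so
\begin{equation}\label{outer}
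|w|\leq C_1\e\,\frac{T^*-t}\varrho.
\end{equation}

Both $\dot u$ and $\del u/\del y^i$ solve the linearization of \eqref{graph} at $u$. Their quotient thus satisfies $\dot w=Pw$, where $P$ is elliptic and has no term of order zero. By Lemma \ref{Reg}, for functions $\psi=\psi(y,t)$,
\[
|P\psi|\leq C\big(\T^{1-p}|D_y^2\psi|+\T^{-p}|D_y\psi|\big).
\]
On the region $\{K\T\leq|y|\leq4\varrho,\ t_2\leq t\leq t_3\}$ consider
\[
\psi_1=|y|-\frac K2\T,\qquad\psi_2=\frac{T^*-t}\varrho\Big(\frac{|y|}{4\varrho}\Big)^N.
\]
We find
\[
(\del_t-P)\psi_1\geq\Big(\frac K2-C\Big)\T^{-p},\qquad(\del_t-P)\psi_2\geq\Big(\frac{N-1}2-\frac{CN}K-\frac{CN^2}{K^2}\Big)\frac{\psi_2}{T^*-t},
\]
and both are positive for large $K$. By \eqref{inner} and \eqref{outer} we have $|w|\leq A\psi_1+C_1\e\psi_2$ on the parabolic boundary. By the maximum principle this holds in the whole region. Together with \eqref{inner} we obtain
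\[
|w|\leq2A\varrho+C_1\e4^{-N}\frac{T^*-t}\varrho\qquad\text{for }|y|\leq\varrho.
\]
Integration in $y$ gives
\[
|u(y,\omega,t_3)-u(0,\omega,t_3)|\leq C(A\eta^2+\e4^{-N})\T(t_3)\qquad\text{for }|y|\leq\varrho(t_3).
\]
For $N$ large and $\eta$ small this is at most $\frac\e4\T(t_3)$. In view of \eqref{inner} the proof is complete.
\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{Main}(iv)]
The first inclusion follows from \eqref{wide}. For the second one, decrease $\eta$ such that Lemma \ref{Reg} applies for $|y|\leq\varrho$. There $F$ is comparable to $\T^{-1}$, and Proposition \ref{Lower} gives
\[
-D_y^2u\geq\kappa_1\,\mathrm{id}\geq c^{-1}\T^{-p}\,\mathrm{id}.
\]
By \eqref{core}, $|D_yu(0,\omega,t)|\leq c\T^{1-p}=o(\varrho\T^{-p})$. Since $\varrho^2\T^{-p}$ is a constant multiple of $\T$, there is $b>0$, such that for $t$ close to $T^*$
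\[
u(y,\omega,t)\leq(1-b)u(0,\omega,t)\qquad\text{for }|y|=\varrho.
\]
Let $(y,r\omega)\in\hat M_t$ with $r\geq0$ and $s=\varrho/|y|\leq1$. The segment from this point to $(0,u(0,\omega,t)\omega)$ lies in $\hat M_t$, and hence
\[
(1-s)u(0,\omega,t)+sr\leq(1-b)u(0,\omega,t).
\]
This implies $s\geq b$, i.e.\ $|y|\leq\varrho/b$, as well as $r\leq u(0,\omega,t)\leq2\T$. For $|y|\leq\varrho$ we use \eqref{wide}.
\end{proof}

\section{Self-similar solutions}
We prove Theorem \ref{Shrinker} by shooting from the equator, with a parameter which runs from the cylinder to the sphere. Put
\[
q=\frac1p\in\Big(1,\frac{n+2}n\Big),\qquad f(z)=F(z,1,\dots,1),\qquad\Phi(z)=\frac{f(z)}{zf'(z)}.
\]
Since $(0,1,\dots,1)\in\G$, both $f$ and $f'$ are positive on an open interval containing $[0,1]$. So $\Phi(z)\to\infty$ as $z\downarrow0$, and Euler's relation gives $\Phi(1)=n$.

Let $(y(s),x(s))$, $x>0$, be a plane curve with $y'=\cos\vt$ and $x'=-\sin\vt$, and rotate it around the $y$-axis. The principal curvatures are $\vt'$ and, $n-1$ times, $\lambda=x^{-1}\cos\vt$. Define
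\[
z=\frac{\vt'}\lambda,\qquad h=y\sin\vt+x\cos\vt,\qquad b=y\cos\vt-x\sin\vt.
\]
Then \eqref{soliton} becomes
\begin{equation}\label{ODE}
\lambda f(z)=h^q.
\end{equation}
For $z$ near $[0,1]$ this is a smooth first order system for $(y,x,\vt)$. We start at $y=\vt=0$ with $z=z_0\in[0,1]$, that is, with $x^{q+1}=f(z_0)$. Direct computation gives $h'=z\lambda b$, $h\lambda-1=\lambda b\tan\vt$ and
\begin{gather}
\lambda'=\lambda^2(1-z)\tan\vt,\qquad b'=1-z-z\lambda b\tan\vt,\label{lb}\\
(\log f(z))'=qz\lambda\frac bh-\lambda(1-z)\tan\vt.\label{logf}
\end{gather}
For $z_0\in(0,1)$ let $[0,s^*)$ be the maximal interval on which the solution exists with $x>0$, $\vt<\frac\pi2$ and $0<z<1$.

\begin{lemma}\label{Alt}
For $i=0,1$ let $U_i$ be the set of those $z_0\in(0,1)$ for which $x(s^*)>0$ and $z(s^*)=i$. These sets are open. If $z_0\in(0,1)$ lies in neither of them, the curve and its reflection in $\{y=0\}$ generate a hypersurface as claimed in Theorem \ref{Shrinker}.
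\end{lemma}

\begin{proof}
The angle $\vt$ increases and $x$ stays positive, so $s^*<\infty$. By \eqref{lb}, $b>0$ on $(0,s^*)$, so $\lambda$ and $h$ increase. As $h$ is bounded and $f(0)>0$, \eqref{ODE} bounds $\lambda$. Hence all quantities have limits at $s^*$.

If $x(s^*)>0$, then $\cos\vt=\lambda x>0$ at $s^*$ and the solution extends. So $z(s^*)\in\{0,1\}$. By \eqref{lb} we still have $b(s^*)>0$, and \eqref{logf} shows $z'(s^*)\neq0$. Thus $U_0$ and $U_1$ are open.

If $x(s^*)=0$, then $\vt(s^*)=\frac\pi2$. Since $d\log\lambda=-(1-z)\,d\log x$ and $\lambda$ is bounded, $z(s^*)=1$. So all principal curvatures have the same positive limit at the pole, and the closed hypersurface is of class $C^2$ and strictly convex. A $C^2$-solution of a smooth elliptic equation is smooth, cf.\ \cite[Lemma~17.16]{GT}. It is not a sphere because $z_0<1$.
\end{proof}

To decide between the alternatives we use the ratio
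\[
w=\frac{(\log h)'}{(\log\lambda)'}=\frac{zb}{(1-z)h\tan\vt}>0.
\]
It would be identically $1$ on an ellipsoid, and it tends to $1$ as $s\to0$. In the rest of this section a dot denotes the derivative with respect to $\xi=\log(x(0)/x)$, for which $\xi'=\lambda\tan\vt$. The identities above give
\[
\dot\vt=z\cot\vt,\qquad\frac{\dot h}h=(1-z)w,\qquad\frac{\dot b}b=\frac{z\cot^2\vt}w-1,
\]
and therefore
\begin{align}
\dot z&=z(1-z)\Phi(z)(qw-1),\label{z}\\
\dot w&=w\big(\Phi(z)(qw-1)-1-z-(1-z)w\big)+z(1-w)\cot^2\vt.\label{w}
\end{align}
We may write \eqref{w} as
\[
\dot w=(q-1)\Phi(z)-2+(W-z\cot^2\vt)(w-1),
\]
where $W$ is locally bounded up to $\xi=0$. Gronwall's inequality shows:
\begin{equation}\label{sign}
\begin{split}
&\text{if }(q-1)\Phi(z)\leq2\text{ on }[0,\xi_0],\text{ then }w\leq1\text{ on }[0,\xi_0];\\
&\text{if }(q-1)\Phi(z)\geq2\text{ on }[0,\xi_0],\text{ then }w\geq1\text{ on }[0,\xi_0].
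\end{split}
\end{equation}

\begin{lemma}\label{NearSphere}
If $z_0$ is close to $1$, then $z_0\notin U_1$.
\end{lemma}

\begin{proof}
Since $n(q-1)<2$, there is $z_1\in(0,1)$ with $(q-1)\Phi\leq2$ on $[z_1,1]$. Let $z_0>z_1$. As long as $z\geq z_1$ we have $w\leq1$, and by \eqref{z} the $\xi$-derivative of $\log(1-z)$ is bounded by $C$. So $z$ cannot reach $1$ at a finite $\xi$, unless it has first dropped to $z_1$.

Suppose that this happens for the first time at $\xi_1$. By the same bound, $\xi_1$ is large if $z_0$ is close to $1$. As $\cos\vt\leq e^{-z_1\xi_1}$ for $\xi\geq\xi_1$, we may assume $(q-1)\cot^2\vt<1$ from there on. At $\xi_1$ we have $\dot z\leq0$, i.e.\ $qw\leq1$. Whenever $qw=1$ and $\xi\geq\xi_1$, \eqref{w} gives
\[
q\dot w\leq-1+(q-1)\cot^2\vt<0.
\]
So $qw\leq1$ persists, and $z$ never increases again.
\end{proof}

\begin{lemma}\label{NearCyl}
If $z_0$ is close to $0$, then $z_0\in U_1$.
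\end{lemma}

\begin{proof}
Let $S$ be large. The constants $C$ do not depend on $S$, and $z_0$ is chosen small depending on $S$. As $z_0\to0$, the solution converges on $[0,S]$ to the cylinder, on which $z=\vt=0$, $b=y=s$ and $h$ is constant. By \eqref{sign} and \eqref{z}, for small $z_0$ we have $w\geq1$ and $z$ increases on $[0,S]$. In particular $S<s^*$. By \eqref{logf},
\begin{equation}\label{dtheta}
\frac d{d\vt}\log f(z)=\Big(q-\frac1w\Big)\frac bh=q\frac bh-\frac{1-z}z\tan\vt.
\end{equation}
Hence $dz/d\vt\geq S/C$ on $[\frac S2,S]$. Since $\vt'=z\lambda$ increases, $\vt(S)-\vt(\frac S2)\geq\frac12\vt(S)$. For large $S$ and small $z_0$ we conclude that at $s=S$
\[
z>\tan\vt,\qquad\vt\leq\frac1S,\qquad y\geq\frac S2.
\]

For $s\geq S$ and $\vt\leq1$, the definitions of $b$ and $h$ and the bound $x\leq C$ give $b/h\geq C^{-1}(\vt+S^{-1})^{-1}$. Fix a small $\vt_1>0$, independent of $S$. As long as $\vt\leq\vt_1$ and $\tan\vt\leq z<1$, the second expression in \eqref{dtheta} yields
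\[
\frac{dz}{d\vt}\geq\frac1{C(\vt+S^{-1})}>\frac d{d\vt}\tan\vt.
\]
So the inequality $z\geq\tan\vt$ persists. For large $S$ the integral of the middle term over $[S^{-1},\vt_1]$ exceeds $1$. Therefore $\vt(s^*)<\vt_1$. This excludes $x(s^*)=0$, and $z\geq\tan\vt$ excludes $z(s^*)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Shrinker}]
By Lemmata \ref{NearSphere} and \ref{NearCyl}, the open set $U_1$ has a boundary point $z_0\in(0,1)$. It does not belong to $U_1$. It does not belong to $U_0$ either, since $U_0$ is open and disjoint from $U_1$. Now apply Lemma \ref{Alt}.
\end{proof}

\section{Concluding remarks}
The threshold $p=1$ comes from the cylinders and cannot be seen at the sphere. For the rescaled flow, bending the generators of a cylinder inwards is a perturbation with eigenvalue $p-1$. For $p<1$ the cylinder therefore attracts convex solutions, provided that its cross section is stable. For $F=H$ and $\frac n{n+2}<p<1$, each of the cylinders $\R^{n-k}\times\Sp^k$, $1\leq k\leq n-1$, is the blow-up for an open set of strictly convex initial hypersurfaces. The Gauss curvature escapes this mechanism because it vanishes on all cylinders.

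The symmetry in Theorem \ref{Main} is imposed exactly when the cross section $\Sp^k$ has a neutral or unstable mode of degree two. We have not determined what happens to non-symmetric perturbations in that range. Neither do we classify all possible limits for $p<1$. By Theorem \ref{Shrinker}, such a classification has to contain more than spheres and cylinders.

\end{document}
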